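\documentclass[12pt,tbtags,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\HP}{\mathcal P}
\newcommand{\HO}{\mathcal O}
\newcommand{\HL}{\mathcal L}
\newcommand{\Fock}{\mathcal F^2_d}
\newcommand{\Bd}{\mathbb B_d}
\newcommand{\D}{\mathbb D}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Mult}{\operatorname{Mult}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Powers of free outer functions in complete Pick spaces}
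\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46E22; Secondary: 30H10, 47B32}
\keywords{Complete Pick kernel, contractive inequality, weak product}

\begin{abstract}
Kulikov proved a sharp form of the Hardy--Littlewood inequality: if $f\in H^2$ is outer and $t\ge1$, then $f^t$ has norm at most $\|f\|^t$ in the space whose kernel is the $t$-th power of the Szeg\H{o} kernel. We prove this inequality for every normalized complete Pick kernel and every function that is free outer in the sense of Aleman, Hartz, McCarthy and Richter. It fails for cyclic functions. The proof depends on a second inequality, $\|M_\psi^*g\|\le\|\psi f\|$, where $\psi$ is a multiplier and $f$ is the free outer factor of $g$. This sharpens Hartz's column-row theorem. It also shows that the Riesz factorization in the weak product is unique, and that the extreme points of the unit ball of the weak product are the squares of free outer functions.
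\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\HH$ be a separable Hilbert function space on a set $X$, with reproducing kernel $s$ and multiplier algebra $\Mult(\HH)$. Throughout, $s$ is a complete Pick kernel normalized at a point $x_0$. Thus
$$s_y(x)=\frac1{1-\la u(x),u(y)\ra}$$
for a map $u:X\to\Bd$ with $u(x_0)=0$ and $d\in\N\cup\{\infty\}$. We fix $u$. The Hardy space $H^2$, the Dirichlet space $D$ and the Drury--Arveson space $H^2_d$ are all of this kind. For $t>0$ the principal power $s^t$ is again positive definite. We denote its space by $\HH(s^t)$ and its norm by $\|\cdot\|_{s^t}$.

It is a general fact about products of kernels that
\begin{equation}\label{product}
\|fg\|_{s^{a+b}}\le\|f\|_{s^a}\|g\|_{s^b}.
\end{equation}
Hence $\|f^n\|_{s^n}\le\|f\|^n$ for $n\in\N$. In $H^2$ this is the inequality of Carleman \cite{Ca} and Burbea \cite{Bu}. Its extension to real exponents was conjectured by Pavlovi\'c and by Brevig, Ortega-Cerd\`a, Seip and Zhao \cite{BOSZ}, and it was proved in \cite{Ku}.

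\begin{theo}[Kulikov]
If $f\in H^2$ and $t>1$, then
$$(t-1)\int_\D|f(z)|^{2t}(1-|z|^2)^{t-2}\,\frac{dA(z)}\pi\le\|f\|_{H^2}^{2t}.$$
\end{theo}

It suffices to know this for outer $f$, and then it reads $\|f^t\|_{s^t}\le\|f\|^t$. Kulikov's proof applies the hyperbolic isoperimetric inequality to level sets. Llinares \cite{Ll} and Brevig, Kulikov, Seip and Zlotnikov \cite{BKSZ} obtained extensions to weighted Dirichlet spaces on the disc. Li and Su \cite{LS} treated the Hardy and Bergman spaces of the ball under an isoperimetric hypothesis, a proof of which appears in the recent preprint \cite{Kal}. For $H^2_d$ these results concern the range $t\ge d$. When $t<d$ the norm of $\HH(s^t)$ involves derivatives, and the inequality can fail with every constant, even for invertible multipliers (Example \ref{ex:cyclic}). For a general complete Pick kernel there is no integral formula for the norm at all.

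We will see that the inequality nevertheless holds in every complete Pick space, once outer functions are understood in the sense of Aleman, Hartz, McCarthy and Richter \cite{AHMR}. For $g\in\HH$ let $P_g(\psi)=\la\psi g,g\ra$, $\psi\in\Mult(\HH)$.

\begin{definition}
A function $f\in\HH$ with $f(x_0)>0$ is free outer if $|g(x_0)|\le f(x_0)$ whenever $P_g=P_f$.
\end{definition}

We have added the normalization $f(x_0)>0$ to the definition in \cite{AHMR}. Building on work of Arias--Popescu \cite{AP}, Davidson--Pitts \cite{DP} and Jury--Martin \cite{JM}, that paper shows that each non-zero $g\in\HH$ can be written uniquely as $g=\varphi f$, where $f$ is free outer, $\|f\|=\|g\|$, and $\varphi$ is a contractive multiplier. One calls $f$ the free outer factor of $g$. Two functions $g,h$ have the same free outer factor exactly when $P_g=P_h$. Free outer functions are cyclic, and in $H^2$ they are the outer functions. See \cite[Theorems 1.4, 1.5 and 6.3]{AHMR}.

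If $f$ is free outer, then the function $\tilde f\in H^2_d$ of least norm with $\tilde f\circ u=f$ has no zeros in $\Bd$. We set $\log f=(\log\tilde f)\circ u$, using the branch that is real at $0$, and $f^t=\exp(t\log f)$. Our main result is the following.

\begin{theorem}\label{main}
Let $\HH$ have a normalized complete Pick kernel $s$. If $f\in\HH$ is free outer and $t\ge1$, then $f^t\in\HH(s^t)$ and
$$\|f^t\|_{s^t}\le\|f\|^t.$$
Equality holds for the kernel functions $f=s_y$. If it holds for some $t>1$, then $f$ is a common eigenvector of the operators $M_\psi^*$, $\psi\in\Mult(\HH)$.
\end{theorem}

In $H^2_d$ and in $D$, equality for $t>1$ therefore occurs only for multiples of kernel functions. We will in fact prove a stronger statement.

\begin{theorem}\label{logthm}
Let $f\in\HH$ be free outer with $\|f\|=1$. Then
$$\|f^\sigma h\|_{s^{1+\sigma}}\le\|h\|\quad\text{for all }\sigma>0,\ h\in\HH,$$
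and the kernel
$$s_y(x)\big(\log s_y(x)-\log f(x)-\overline{\log f(y)}\big)$$
is positive definite.
\end{theorem}

In $H^2_d$ the last assertion is a logarithmic Sobolev inequality that does not involve the dimension. It says that for every polynomial $h$, with homogeneous parts $h_{(n)}$,
$$2\re\la(\log f)h,h\ra\le\sum_{n\ge1}\Big(1+\frac12+\dots+\frac1n\Big)\|h_{(n)}\|^2.$$
Theorem \ref{main} also gives information about functions that are not free outer.

\begin{corollary}
Let $t\ge1$, and let $\nu$ be a positive measure on $X$ such that $\HH(s^t)$ embeds contractively into $L^2(\nu)$. Then $\|g\|_{L^{2t}(\nu)}\le\|g\|$ for every measurable $g\in\HH$.
\end{corollary}

\begin{proof}
If $f$ is the free outer factor of $g\ne0$, then $|g|^{2t}\le|f^t|^2$ on $X$ and $\|f^t\|_{s^t}\le\|g\|^t$.
\end{proof}

For the Szeg\H{o} kernel we recover the Theorem above, with a proof that uses no isoperimetry. We do not obtain Kulikov's inequalities between two Bergman spaces.

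The starting point for these results is an inequality for adjoints of multipliers. Multiplication operators on $H^2$ are hyponormal, whereas those on $H^2_d$ need not be (Example \ref{ex:hypo}). It turns out that hyponormality is restored in every complete Pick space if one passes to the free outer factor on one side.

\begin{theorem}\label{hypo}
If $g\in\HH\setminus\{0\}$ has free outer factor $f$, then
$$\|M_\psi^*g\|\le\|\psi f\|\quad\text{for all }\psi\in\Mult(\HH).$$
\end{theorem}

This is a pointwise form of the column-row theorem of Hartz \cite{Ha}, whose proof was based on the Schur algorithm. Our argument does not use that theorem, and so it provides a new proof.

\begin{corollary}[Hartz]\label{colrow}
If a sequence of multipliers $\{\psi_n\}$ defines a contractive column on $\HH$, then it defines a contractive row.
\end{corollary}

\begin{proof}
We have $\sum_n\|M_{\psi_n}^*g\|^2\le\sum_n\|\psi_nf\|^2\le\|f\|^2=\|g\|^2$.
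\end{proof}

Our last result concerns the weak product $\HH\odot\HH$, which plays the role of $H^1$. It consists of the functions $h=\sum g_nh_n$ with $\sum\|g_n\|\|h_n\|<\infty$, and $\|h\|_\odot$ is the infimum of these sums. By \cite{JM} and \cite{Ha} a single product suffices. By \cite[Theorem 1.11]{AHMR} each non-zero $h$ has a factorization $h=gf$, where $f$ is the free outer factor of $g$ and $\|h\|_\odot=\|g\|^2$. This leaves open which functions $g$ occur, and whether $h$ determines $g$.

\begin{theorem}\label{weak}
(a) If $g\in\HH\setminus\{0\}$ has free outer factor $f$, then $\|gf\|_\odot=\|g\|^2$.

(b) The map $g\mapsto gf$ is a bijection from $\HH\setminus\{0\}$ onto $(\HH\odot\HH)\setminus\{0\}$.

(c) The extreme points of the unit ball of $\HH\odot\HH$ are exactly the functions $cf^2$, where $|c|=1$ and $f$ is free outer with $\|f\|=1$.
\end{theorem}

For $H^2$, part (c) is the theorem of de Leeuw and Rudin \cite{dLR}.

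The paper is arranged as follows. Section \ref{S2} collects background and introduces the polynomials by which we approximate free outer functions. Theorems \ref{hypo} and \ref{weak} are proved in Sections \ref{S3} and \ref{S4}. In Section \ref{S5} we show that $\log f$ is a monotone and concave function of $P_f$, in an operator sense. Section \ref{S6} contains the main step toward Theorem \ref{main}. From Frank and Lieb \cite{FL} we take the idea of combining a second variation with a center of mass condition. From Hang and Wang \cite{HW} we take the observation that this condition is automatic for subcritical problems. An extremal problem among polynomials was used for a related purpose in \cite{Ll}. In our setting the competing functions do not form an open set, and estimates independent of $d$ require variations in the directions $M_{z_i}^*f$ in place of $z_if$. The proofs of Theorems \ref{main} and \ref{logthm} are completed in Section \ref{S7}, and Section \ref{S8} contains examples.

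\section{The Fock space and stable polynomials}\label{S2}

Let $\Fock$ be the space of free power series $\sum_wa_wx^w$ in $d$ non-commuting variables with square summable coefficients. We write $L_\Phi$ for left multiplication by $\Phi$, $\HL$ for the algebra of bounded left multipliers, and $R_i$ for right multiplication by $x_i$. The commutant of the $R_i$ is $\{L_\Phi:\Phi\in\HL\}$, see \cite{DP}.

We identify $H^2_d$ with the symmetric Fock space and write $K_w(z)=(1-\la z,w\ra)^{-1}$. Capital letters denote free power series, and lower case letters their restrictions to $\Bd$. When a function $f\in H^2_d$ is given first, $F$ is its symmetric representative. Products of capital letters are free products.

We use the following facts from \cite[Sections 2, 5, 6 and Theorem 12.1]{AHMR}.

\begin{enumerate}
\item[(F1)] If $\Phi\in\HL$, then $H^2_d$ is invariant under $L_\Phi^*$, and $L_\Phi^*|H^2_d=M_\varphi^*$. Every multiplier of $H^2_d$ arises in this way, and the polynomials are weak*-dense in $\Mult(H^2_d)$.
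\item[(F2)] There is an isometry $U:\HH\to H^2_d$ with $Us_y=K_{u(y)}$ and $U^*h=h\circ u$. The multipliers of $\HH$ are the functions $\varphi\circ u$ with $\varphi\in\Mult(H^2_d)$, and $UM^*_{\varphi\circ u}=M_\varphi^*U$.
\item[(F3)] Let $f\in\HH$, $f(x_0)>0$, and $F=Uf$. The following are equivalent: $f$ is free outer; $Uf$ is free outer in $H^2_d$; the products $QF$, with $Q$ a free polynomial, are dense in $\Fock$; the products $FQ$ are dense in $\Fock$.
\item[(F4)] If $g=\varphi f$ is the factorization of $g\in\HH$ described in the Introduction, then $Ug=\Phi\,Uf$, where $L_\Phi$ is isometric and $\Phi\circ u=\varphi$. In particular, $f=M_\varphi^*g$.
\item[(F5)] If $0<\sum\|g_n\|^2<\infty$, then there are a free outer $f$ and a contractive column of multipliers $\{\varphi_n\}$ with $g_n=\varphi_nf$ and $P_f=\sum P_{g_n}$.
\end{enumerate}

The function $\tilde f$ of the Introduction is $Uf$. Note also that a contractive multiplier $\varphi$ with $|\varphi(x_0)|=1$ is constant, because $\|\varphi\|_\HH\le1$.

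Let $D_r$ be the dilation $F(x)\mapsto F(rx)$. A homogeneous $G\in\Fock$ satisfies $\|L_G\|=\|G\|$. Hence
\begin{equation}\label{dilate}
\|L_{D_rF}\|\le\sum_nr^n\|F_{(n)}\|\le(1-r^2)^{-1/2}\|F\|,\qquad0<r<1.
\end{equation}

\begin{definition}
A polynomial $f\in H^2_d$ is stable if $f(0)>0$ and $L_F$ is invertible.
\end{definition}

In that case $F^{-1}\in\HL$, so $f$ is free outer and $1/f$ is a multiplier. Polynomials always depend on finitely many variables. Adding unused variables replaces $L_F$ by a multiple of itself in the sense of direct sums, so it does not affect stability.

\begin{lemma}\label{approx}
If $f\in H^2_d$ is free outer, then $L_{D_rF}$ is invertible for $0<r<1$, and $f$ is a norm limit of stable polynomials.
\end{lemma}

\begin{proof}
By (F3) there are free polynomials with $Q_nF\to1$ and $FQ_n'\to1$. Applying $D_r$ and \eqref{dilate}, we see that $L_{D_rF}$ is left and right invertible. By \eqref{dilate} again, $D_rF$ is a limit in the norm of $\HL$ of symmetric polynomials with constant term $f(0)$, and these are eventually stable. Finally, $D_rf\to f$.
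\end{proof}

For the rest of this section $d<\infty$. Let $\HP_m\subseteq H^2_d$ be the space of polynomials of degree at most $m$, and let $\Pi_m$ denote truncation of a power series after degree $m$. The space $\HP_m$ is invariant under adjoints of multipliers. By (F4) it contains the free outer factors of its non-zero elements.

\begin{lemma}\label{injective}
If $f\in\HP_m$ is stable, $h\in\HP_m$, and $M_f^*h+M_h^*f=0$, then $h\in i\R f$.
\end{lemma}

\begin{proof}
The operator $S=L_F^*L_H+L_H^*L_F$ is self-adjoint, $R_i^*SR_j=\delta_{ij}S$, and $S1=0$. Cancelling common final letters shows that each entry $\la Sx^v,x^w\ra$ is zero or has one of the forms $\la S1,x^{w'}\ra$, $\la x^{v'},S1\ra$. Thus $S=0$. With $A=HF^{-1}$ this means $L_A+L_A^*=0$. Applying this to $1$ gives $A=-\overline{A(0)}$, so $A$ is an imaginary constant.
\end{proof}

Part (a) of the next lemma is a symmetric case of Popescu's factorization of positive multi-Toeplitz operators \cite{Po}. We include the short proof.

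\begin{lemma}\label{path}
(a) Let $T=\sum_jL_{G_j}^*L_{G_j}$ be a finite sum with $g_j\in\HP_m$. If $T$ is invertible, then $T=L_F^*L_F$ for a unique stable $f\in\HP_m$.

(b) If $f_0,f_1\in\HP_m$ are stable, then the stable polynomials $f_\lambda$ defined by
\begin{equation}\label{segment}
L_{F_\lambda}^*L_{F_\lambda}=(1-\lambda)L_{F_0}^*L_{F_0}+\lambda L_{F_1}^*L_{F_1},\qquad0\le\lambda\le1,
\end{equation}
depend smoothly on $\lambda$.
\end{lemma}

\begin{proof}
(a) Give $\Fock$ the equivalent inner product $\la T\cdot,\cdot\ra$. The $R_i$ remain isometries with orthogonal ranges, and these ranges add up to the hyperplane $\{G:G(0)=0\}$. Let $E$ be a unit vector orthogonal to this hyperplane. Since only $0$ vanishes to infinite order, the Wold decomposition shows that $\{Ex^w\}$ is an orthonormal basis. Thus $L_E$ is bounded and invertible, and $L_E^*TL_E=I$. We may assume $E(0)>0$ and put $F=E^{-1}$. Then $T=L_F^*L_F$, and $F=L_E^*T1$ lies in $\HP_m$ because $T1$ does. Finally, $T1=M_f^*f$ determines $P_f$, and hence $f$.

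(b) The map $f\mapsto M_f^*f$ is a polynomial self-map of the real vector space $\{f\in\HP_m:f(0)\in\R\}$. The stable polynomials form an open subset, on which this map is injective. Its derivative there is injective by Lemma \ref{injective}. Now apply the inverse function theorem.
\end{proof}

\section{Adjoints of multipliers}\label{S3}

\begin{lemma}\label{hessian}
If $d<\infty$ and $f$ is stable, then $|\la hk/f,f\ra|\le\|h\|\|k\|$ for all polynomials $h,k$.
\end{lemma}

\begin{proof}
Choose $m$ with $f,h,k\in\HP_m$. On $\HP_m$ consider the symmetric bilinear form $B_f(h,k)=\la hk/f,f\ra$ and the real quadratic form
$$Q_f(h)=\|h\|^2+\re B_f(h,h).$$
A vector $h$ lies in the radical of $Q_f$ if and only if
\begin{equation}\label{radical}
\la k,h\ra+B_f(h,k)=0\quad\text{for all }k\in\HP_m,
\end{equation}
since the left side is complex linear in $k$. Both terms depend only on $\Pi_mk$. So we may take $k=\psi f$ for any polynomial $\psi$, and we obtain $\la\psi,M_f^*h+M_h^*f\ra=0$. By Lemma \ref{injective}, $h\in i\R f$. Conversely, $h=if$ satisfies \eqref{radical}. Hence $Q_f$ has nullity one for every stable $f\in\HP_m$.

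Join $f_0=1$ to $f_1=f$ by the path \eqref{segment}. A continuous family of quadratic forms of constant nullity has constant signature, and $Q_1(h)=\|h\|^2+\re h(0)^2\ge0$. Therefore $Q_f\ge0$. Multiplying $h$ by a unimodular constant gives $|B_f(h,h)|\le\|h\|^2$. By polarization, $|B_f(h,k)|\le\frac12(\|h\|^2+\|k\|^2)$, and the lemma follows by scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hypo}]
We first show that every free outer $f\in\HH$ satisfies
\begin{equation}\label{hankel}
|\la\psi_1\psi_2f,f\ra|\le\|\psi_1f\|\|\psi_2f\|,\qquad\psi_1,\psi_2\in\Mult(\HH).
\end{equation}
Suppose that $\HH=H^2_d$. If $\psi_1,\psi_2$ are polynomials, then \eqref{hankel} follows from Lemmas \ref{hessian} and \ref{approx}. By (F1) and convexity, the polynomials are dense in $\Mult(H^2_d)$ in the strong operator topology. Approximating $\psi_1$ and then $\psi_2$ gives \eqref{hankel} for all multipliers. Since $f$ is cyclic, \eqref{hankel} is equivalent to $\|M_\psi^*f\|\le\|\psi f\|$.

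In general, identify $\HH$ with $U\HH$, and let $P$ be the projection of $H^2_d$ onto it. For $\psi_1,\psi_2\in\Mult(H^2_d)$ we have $M_{\psi_2}^*f\in\HH$. By the case just proved,
$$|\la\psi_2f,M_{\psi_1}^*f\ra|=|\la P(\psi_1f),M_{\psi_2}^*f\ra|\le\|P(\psi_1f)\|\,\|\psi_2f\|.$$
As $f$ is cyclic in $H^2_d$, it follows that $\|M_{\psi_1}^*f\|\le\|P(\psi_1f)\|$. By (F2) this gives \eqref{hankel} in $\HH$.

Now let $g=\varphi f$, and take $\Phi$ as in (F4). For $|\lambda|<1$ we have $U(f+\lambda g)=(1+\lambda\Phi)Uf$, and $1+\lambda\Phi$ is invertible in $\HL$. By (F3), $f+\lambda g$ is a constant multiple of a free outer function. Apply \eqref{hankel} to this function and the multipliers $\psi_j/(1+\lambda\varphi)$. With $y_\lambda=\psi_1\psi_2f/(1+\lambda\varphi)$ we get
$$|\la y_\lambda,f\ra+\overline\lambda\la y_\lambda,g\ra|\le\|\psi_1f\|\|\psi_2f\|.$$
The vector $y_\lambda$ is analytic in $\lambda$. Multiplying by $\lambda$ and averaging over $|\lambda|=r$, we obtain $r^2|\la y_0,g\ra|\le r\|\psi_1f\|\|\psi_2f\|$. Letting $r\to1$ gives
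\begin{equation}\label{hankel2}
|\la\psi_1\psi_2f,g\ra|\le\|\psi_1f\|\|\psi_2f\|.
\end{equation}
The theorem follows because $f$ is cyclic.
\end{proof}

\section{Extreme points in weak products}\label{S4}

\begin{proof}[Proof of Theorem \ref{weak}]
(a) By \eqref{hankel2}, the formula $B(\psi_1f,\psi_2f)=\la\psi_1\psi_2f,g\ra$ extends to a contractive bilinear form on $\HH$. It satisfies $B(\psi h,k)=B(h,\psi k)$ for all multipliers $\psi$. We claim that
$$b\Big(\sum g_nh_n\Big)=\sum B(g_n,h_n)$$
is well defined on $\HH\odot\HH$.

Suppose that $\sum g_nh_n=0$, where we may assume $\|g_n\|=\|h_n\|$ and $0<\sum\|g_n\|^2<\infty$. By (F5), $g_n=\varphi_ne$ with $e$ free outer and $\{\varphi_n\}$ a contractive column. By Corollary \ref{colrow} the series $\sum\varphi_nh_n$ converges in $\HH$. Its sum is $0$, since $e$ has no zeros. Hence $\sum B(g_n,h_n)=B(e,\sum\varphi_nh_n)=0$, as claimed.

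Thus $\|b\|\le1$ and $b(gf)=\|g\|^2$. This gives $\|gf\|_\odot\ge\|g\|^2$, and the reverse inequality is trivial.

(b) Surjectivity is \cite[Theorem 1.11]{AHMR}. Let $\|g\|=1$, and let $b$ be any functional on $\HH\odot\HH$ with $\|b\|=b(gf)=1$. The functional $k\mapsto b(gk)$ on $\HH$ is contractive and has the value $1$ at $f$, so it equals $\la k,f\ra$. Hence
\begin{equation}\label{state}
b(\psi gf)=P_f(\psi),\qquad\psi\in\Mult(\HH).
\end{equation}
If $gf=g'f'$, where $f'$ is the free outer factor of $g'$, then $\|g'\|=1$ by (a), and \eqref{state} gives $P_f=P_{f'}$. So $f=f'$ and $g=g'$.

(c) Let $g=\varphi f$ with $\|g\|=1$ and $\varphi$ non-constant. Put $\kappa=\|f+g\|^2$. Then $\|f-g\|^2=4-\kappa$ and $0<\kappa<4$. Moreover,
$$gf=\frac\kappa4\,\frac{(f+g)^2}{\kappa}+\frac{4-\kappa}4\,\frac{-(f-g)^2}{4-\kappa}$$
is a convex combination of two points of the unit ball. If $gf$ were extreme, then $(1+\varphi)^2=\kappa\varphi$. Both roots of this quadratic equation have modulus one, so $\varphi$ would be constant. Hence every extreme point has the form $cf^2$.

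Conversely, let $f$ be free outer, $\|f\|=1$, and $f^2=\frac12(h_1+h_2)$ with $\|h_j\|_\odot\le1$. Choose $b$ with $\|b\|=b(f^2)=1$. Then $b(h_j)=1$, so $h_j=g_jf_j$ with $\|g_j\|=1$ and $f_j$ the free outer factor of $g_j$. By \eqref{state}, $P_f=\frac12(P_{f_1}+P_{f_2})$. By (F5) it follows that $f_j=\psi_jf$ for multipliers with $\|\psi_1\|^2_\HH+\|\psi_2\|_\HH^2\le2$. Write $g_j=\varphi_jf_j$. Then
$$2=\big(\varphi_1\psi_1^2+\varphi_2\psi_2^2\big)(x_0)\le\psi_1(x_0)^2+\psi_2(x_0)^2\le\|\psi_1\|^2_\HH+\|\psi_2\|^2_\HH\le2.$$
Thus each $\psi_j$ is constant and $\varphi_j(x_0)=1$. This forces $\psi_j=\varphi_j=1$, and so $h_j=f^2$.
\end{proof}

\section{Logarithms of free outer functions}\label{S5}

For $a\in\Mult(H^2_d)$ we write $a\succeq0$ if $\re M_a\ge0$. In that case $e^{-\sigma a}$ is a contractive multiplier for every $\sigma\ge0$.

\begin{prop}\label{loewner}
Let $d<\infty$, let $f_0,f_1$ be stable polynomials, and let $f_\lambda$ be given by \eqref{segment}. Then each $\log f_\lambda$ is a multiplier, and

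(a) if $L_{F_0}^*L_{F_0}\le L_{F_1}^*L_{F_1}$, then $\log f_1-\log f_0\succeq0$,

(b) $\log f_\lambda-(1-\lambda)\log f_0-\lambda\log f_1\succeq0$ for $0\le\lambda\le1$.
\end{prop}

\begin{proof}
Use primes for derivatives in $\lambda$, and drop the subscript. Put $A=F'F^{-1}$ and $B=F''F^{-1}$. These are continuous functions of $\lambda$ with values in $\HL$, and
$$(\log f)'=a,\qquad(\log f)''=b-a^2.$$
Integrating along a path that starts at $1$ shows that the logarithm of a stable polynomial is a multiplier.

Let $S=L_{F_1}^*L_{F_1}-L_{F_0}^*L_{F_0}$. Differentiate \eqref{segment} once and twice, and multiply by $(L_F^{-1})^*$ on the left and by $L_F^{-1}$ on the right. This gives
$$2\re L_A=(L_F^{-1})^*SL_F^{-1},\qquad\re L_B=-L_A^*L_A.$$
If $S\ge0$, then compressing the first identity to $H^2_d$ yields $a\succeq0$. This proves (a).

Let $h\in H^2_d$ be free outer. By the second identity and \eqref{hankel},
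$$\re P_h(b-a^2)=-\|AH\|^2-\re\la a^2h,h\ra\le-\|ah\|^2+|\la a^2h,h\ra|\le0.$$
Every non-zero $h$ has the same functional $P_h$ as its free outer factor. So $\lambda\mapsto\re P_h(\log f_\lambda)$ is concave for all $h$, which is (b).
\end{proof}

From now on we will often use that the closed unit ball of a Hilbert function space, or of its multiplier algebra, is closed under pointwise limits.

\begin{corollary}\label{apriori}
Let $f\in H^2_d$ be free outer with $\|f\|=1$, and let $0<\tau<1$. Then
$$\|f^\tau\|\le1\quad\text{and}\quad\|D_rf^\tau\|_{\Mult(H^2_d)}\le(1-r^2)^{-\tau/2},\qquad0<r<1.$$
\end{corollary}

\begin{proof}
By Lemma \ref{approx} we may assume that $d<\infty$ and that $f$ is stable. Proposition \ref{loewner}(b), with $f_0=1$ and $f_1=f$, gives $f^\tau=e^{-a}f_\tau$ with $a\succeq0$. Since $\|f_\tau\|=1$ by \eqref{segment}, the first inequality follows. For the second, apply Proposition \ref{loewner}(a) to $f_0=D_rf$ and the constant $f_1=(1-r^2)^{-1/2}$. Its hypothesis holds by Lemma \ref{approx} and \eqref{dilate}.
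\end{proof}

\section{A subcritical extremal problem}\label{S6}

Let $\HH_\beta$ be the space on $\Bd$ with kernel $K^\beta$. Its norm is
$$\|v\|_\beta^2=\sum_{n\ge0}\frac{\|v_{(n)}\|^2}{c_n(\beta)},\qquad c_n(\beta)=\frac{\beta(\beta+1)\cdots(\beta+n-1)}{n!}.$$
Norms and inner products without a subscript refer to $\HH_1=H^2_d$. If $\beta\ge1$, then $K^{\beta-1}$ is positive definite. Hence contractive multipliers of $H^2_d$ are contractive on $\HH_\beta$, and $(M_{z_1},\dots,M_{z_d})$ is a row contraction on $\HH_\beta$.

In this section we fix $d<\infty$ and $1<t<2$, and we put $\tau=t-1$. Let $\HO$ be the set of free outer functions of norm one in $H^2_d$, and define
$$C(\beta)=\sup_{f\in\HO}\|f^t\|_\beta^2,\qquad t<\beta\le2.$$
Clearly $C(\beta)\ge1$. Our aim is to show that $C(\beta)=1$.

\begin{lemma}\label{compact}
For $t<\beta\le2$ the set $\{f^t:f\in\HO\}$ is relatively compact in $\HH_\beta$. The function $C$ is continuous and non-increasing, and $C(2)=1$.
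\end{lemma}

\begin{proof}
We have $1/c_n(\beta)=(\beta-1)\int_0^1\rho^n(1-\rho)^{\beta-2}d\rho$. For $f\in\HO$, Corollary \ref{apriori} gives $\|D_rf^t\|\le(1-r^2)^{-\tau/2}$. Therefore
$$\|f^t\|_\beta^2=(\beta-1)\int_0^1\|D_{\sqrt\rho}f^t\|^2(1-\rho)^{\beta-2}d\rho\le\frac{\beta-1}{\beta-t}.$$
If $t<\beta'<\beta$, then $c_n(\beta')/c_n(\beta)\to0$. Hence $\|f^t-\Pi_mf^t\|_\beta\to0$, uniformly for $f\in\HO$ and for $\beta$ in compact subsets of $(t,2]$. Compactness and continuity follow, and monotonicity is obvious. Finally, $\|f^t\|_2\le\|f\|\|f^\tau\|\le1$ by \eqref{product} and Corollary \ref{apriori}.
\end{proof}

Fix $\beta\in(t,2]$ for the moment, and let $m\ge1$. Summation by parts shows that
$$\|\Pi_mv\|_\beta^2=\sum_{k=0}^m\gamma_k\|\Pi_kv\|^2,\qquad\text{where }\gamma_k>0,\ \gamma_0=1-1/\beta.$$
Since $\Pi_k(av)=\Pi_k(a\,\Pi_kv)$, it follows that for $a\succeq0$ and every power series $v$
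\begin{align}
\|\Pi_m(e^{-a}v)\|_\beta&\le\|\Pi_mv\|_\beta,\label{loss1}\\
\re\la\Pi_m(av),\Pi_mv\ra_\beta&\ge\gamma_0\,|v(0)|^2\re a(0).\label{loss2}
\end{align}
Set
$$C_m=\sup\{\|\Pi_mf^t\|_\beta^2:f\in\HO\cap\HP_m\}.$$
If $\re h(0)>0$, then $h^t$ makes sense as a power series at $0$, whether or not $h$ has zeros. The next lemma shows that the constraint in the definition of $C_m$ can be ignored near a maximizer.

\begin{lemma}\label{local}
The supremum $C_m$ is attained at some $f\in\HO\cap\HP_m$. Moreover,
$$\|\Pi_mh^t\|_\beta^2\le C_m\|h\|^{2t}$$
for all $h$ in a neighborhood of $f$ in $\HP_m$.
\end{lemma}

\begin{proof}
By Lemma \ref{approx}, applied to dilations, there is a maximizing sequence of stable polynomials $f_n$. We may assume $f_n\to h_0$. Let $f\in\HO\cap\HP_m$ be the free outer factor of $h_0$. By (F4), $L_{H_0}^*L_{H_0}=L_F^*L_F$. Hence there are positive numbers $\varepsilon_n\to0$ with
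$$L_{F_n}^*L_{F_n}\le L_F^*L_F+\varepsilon_nI=L_{G_n}^*L_{G_n},$$
where $g_n\in\HP_m$ is the stable polynomial provided by Lemma \ref{path}. Proposition \ref{loewner}(a) and \eqref{loss1} give $\|\Pi_mf_n^t\|_\beta\le\|\Pi_mg_n^t\|_\beta$.

Since $FG_n^{-1}$ is contractive, $g_n(0)\ge f(0)$. Any limit point $g$ of $\{g_n\}$ thus satisfies $P_g=P_f$ and $g(0)\ge f(0)$. Then $g=\varphi f$ for a contractive multiplier with $\varphi(0)\ge1$, so $g=f$. Hence $g_n\to f$, and $f$ is a maximizer.

For the second assertion we may assume that $\|h\|=1$ and $h(0)>0$. Write $h=\theta g$, where $g\in\HO\cap\HP_m$ is the free outer factor, and put $\eta=1-\theta(0)\ge0$. As $h\to f$, every limit point $g_*$ of $g$ satisfies $P_{g_*}=P_f$, and so $g_*(0)\le f(0)$. Since $g(0)\ge h(0)$, we conclude that $g(0)\to f(0)$ and $\eta\to0$.

Let $e$ be a homogeneous polynomial of positive degree and norm one. The compression of $M_\theta$ to the span of $1$ and $e$ is a triangular contraction with both diagonal entries $\theta(0)$. Therefore $|\la\theta,e\ra|\le1-\theta(0)^2\le2\eta$. Thus $a=1-\theta$ satisfies $a\succeq0$, $a(0)=\eta$, and $\Pi_ma=O(\eta)$. It follows that
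$$\Pi_mh^t=\Pi_mg^t-t\,\Pi_m(ag^t)+O(\eta^2),$$
with constants that are uniform for $h$ near $f$. By \eqref{loss2},
$$\|\Pi_mh^t\|_\beta^2\le C_m-2t\gamma_0\,g(0)^{2t}\eta+O(\eta^2).$$
This is at most $C_m$ when $h$ is close to $f$.
\end{proof}

\begin{prop}\label{extremal}
Let $t<\beta\le2$ and $C=C(\beta)$. There is a zero-free $f\in H^2_d$ with $f(0)>0$, $\|f\|=1$, $\|f^\tau\|\le1$ and $\|f^t\|_\beta^2=C$, such that for all $h\in H^2_d$
\begin{align}
\la hf^\tau,f^t\ra_\beta&=C\la h,f\ra,\label{E1}\\
t\|hf^\tau\|_\beta^2&\le C\big(\|h\|^2+\tau|\la h,f\ra|^2\big),\label{E2}
\end{align}
and such that
\begin{equation}\label{E3}
\la z_if,f\ra=0,\qquad i=1,\dots,d.
\end{equation}
\end{prop}

\begin{proof}
Let $f_m$ be the maximizer from Lemma \ref{local}, and let $h\in\HP_m$. The function
$$\zeta\mapsto\log\|\Pi_m(f_m+\zeta h)^t\|_\beta^2-t\log\|f_m+\zeta h\|^2$$
of the complex variable $\zeta$ has a local maximum at $0$. For an analytic vector function $y(\zeta)$,
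$$\partial\log\|y\|^2=\frac{\la y',y\ra}{\|y\|^2},\qquad\partial\bar\partial\log\|y\|^2=\frac{\|y'\|^2}{\|y\|^2}-\frac{|\la y',y\ra|^2}{\|y\|^4}.$$
The vanishing of the gradient and the sign of the Laplacian therefore give
\begin{equation}\label{Em}
\begin{aligned}
\la\Pi_m(hf_m^\tau),\Pi_mf_m^t\ra_\beta&=C_m\la h,f_m\ra,\\
t\|\Pi_m(hf_m^\tau)\|_\beta^2&\le C_m\big(\|h\|^2+\tau|\la h,f_m\ra|^2\big).
\end{aligned}
\end{equation}

Clearly $C_m\le C$. Also $\liminf C_m\ge\|g^t\|_\beta^2$ for each stable $g$ of norm one, so $C_m\to C$ by Lemma \ref{approx}. By Lemma \ref{compact} we may pass to a subsequence along which $f_m\to f$ weakly in $H^2_d$ and $f_m^t\to v$ in the norm of $\HH_\beta$. Then $\|v\|_\beta^2=C$, so $f\ne0$. By Hurwitz's theorem $f$ has no zeros. Hence $v=f^t$, and $\|f^\tau\|\le1$ by Corollary \ref{apriori}.

For a polynomial $h$, the functions $\Pi_m(hf_m^\tau)$ are bounded in $\HH_\beta$ and converge weakly to $hf^\tau$. Thus \eqref{Em} gives \eqref{E1} and \eqref{E2} for polynomials. By \eqref{E2}, multiplication by $f^\tau$ is bounded from $H^2_d$ to $\HH_\beta$, so both statements extend to all $h\in H^2_d$. Taking $h=f$ in \eqref{E1} shows that $\|f\|=1$.

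It remains to prove \eqref{E3}. For $w\in\Bd$ let $\phi_w$ be the involutive automorphism of $\Bd$ that exchanges $0$ and $w$, and let $k_w=K_w/\|K_w\|$. By \cite[Theorem 2.2.2]{Ru}, $k_w\circ\phi_w=1/k_w$, and
$$W_\beta h=k_w^\beta\,(h\circ\phi_w)$$
defines a unitary operator on $\HH_\beta$. The operator $W_1$ conjugates $M_\psi$ into $M_{\psi\circ\phi_w}$, so it preserves the relation $P_g=P_h$. A free outer function maximizes the modulus at $w$ within its class. Hence $W_1f_m$ is a unimodular multiple of an element of $\HO$, and
$$\|k_w^t\,(f_m^t\circ\phi_w)\|_\beta^2\le C.$$
Let $m\to\infty$. Since $k_w^t\,(v\circ\phi_w)=W_\beta(k_w^{\beta-t}v)$, we obtain
$$\|k_w^{\beta-t}v\|_\beta^2\le C=\|v\|_\beta^2\qquad\text{for all }w\in\Bd.$$
In multiplier norm, $k_w^{\beta-t}=1+(\beta-t)\la z,w\ra+O(|w|^2)$. As $\beta>t$, it follows that $\la z_iv,v\ra_\beta=0$ for each $i$. Now \eqref{E3} is \eqref{E1} with $h=z_if$.
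\end{proof}

\begin{lemma}\label{gap}
Let $f$ be as in Proposition \ref{extremal}, and let $p=f(0)^2$. If $C>1$, then $p<1$ and
\begin{align}
p^t&\le C\big(1-t(1-p)\big),\label{gap1}\\
\|f^\tau-f(0)^\tau\|_\beta^2&\ge\frac{p\,(1-p^\tau)^2}{1-p^t}.\label{gap2}
\end{align}
\end{lemma}

\begin{proof}
If $p=1$, then $f=1$ and $C=1$. So $p<1$. Put $v_0=f^t-f(0)^t$, so that $\|v_0\|_\beta^2=C-p^t$.

Let $h_i=M_{z_i}^*f$, the adjoint being taken in $H^2_d$. Then
$$\sum_iz_ih_i=f-f(0),\qquad\sum_i\|h_i\|^2=1-p,$$
and $\la h_i,f\ra=0$ by \eqref{E3}. The function $y=(f-f(0))f^\tau=\sum_iz_ih_if^\tau$ vanishes at $0$. Since the coordinates form a row contraction on $\HH_\beta$, \eqref{E2} gives
$$\|y\|_\beta^2\le\sum_i\|h_if^\tau\|_\beta^2\le C(1-p)/t.$$
On the other hand, $\la y,v_0\ra_\beta=\la y,f^t\ra_\beta=C(1-p)$ by \eqref{E1}. The Cauchy--Schwarz inequality yields $tC(1-p)\le C-p^t$, which is \eqref{gap1}.

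Next, \eqref{E1} with $h=1$ shows that $\la f^\tau-f(0)^\tau,v_0\ra_\beta=\sqrt p\,(C-p^\tau)$. Hence
$$\|f^\tau-f(0)^\tau\|_\beta^2\ge p\,(C-p^\tau)\,\frac{C-p^\tau}{C-p^t}.$$
As $p^t<p^\tau<1$, the right side increases with $C\ge1$. This proves \eqref{gap2}.
\end{proof}

\begin{prop}\label{Cone}
We have $C(\beta)=1$ for all $\beta\in(t,2]$.
\end{prop}

\begin{proof}
Suppose not. By Lemma \ref{compact} there are $\beta_0\in(t,2]$ and $\beta_j\uparrow\beta_0$ such that $C(\beta_j)>1$ and $C(\beta_j)\to1$. Let $f_j$ be the corresponding functions from Proposition \ref{extremal}. Put $p_j=f_j(0)^2$ and $\delta_j=1-p_j>0$.

By \eqref{gap1}, every limit point $p$ of $\{p_j\}$ satisfies $p^t\le1-t(1-p)$. By strict convexity of $p^t$, this forces $p=1$. Thus $\delta_j\to0$. With $w_j=f_j^\tau-f_j(0)^\tau$, \eqref{gap2} gives
\begin{equation}\label{lower}
\liminf_{j\to\infty}\frac{\|w_j\|_{\beta_j}^2}{\delta_j}\ge\frac{\tau^2}t.
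\end{equation}

We now estimate the same quantity from above. Fix $m$. Since $\|f_j-f_j(0)\|^2=\delta_j$, the binomial series gives
$$\Pi_mw_j=\tau\,\Pi_m\big(f_j-f_j(0)\big)+O(\delta_j).$$
Moreover, $\|f_j^\tau\|\le1$ implies $\|w_j\|^2\le1-p_j^\tau\le\delta_j$. The sequence $c_n(\beta)$ is increasing and $c_1(\beta)=\beta$. Therefore
$$\limsup_{j\to\infty}\frac{\|w_j\|_{\beta_j}^2}{\delta_j}\le\frac{\tau^2}{\beta_0}+\frac1{c_{m+1}(\beta_0)}.$$
Let $m\to\infty$ and compare with \eqref{lower}. We obtain $\beta_0\le t$, a contradiction.
\end{proof}

\section{Powers of free outer functions}\label{S7}

Let $d<\infty$ and $f\in\HO$. If $1<t<2$, then letting $\beta\downarrow t$ in Proposition \ref{Cone} gives $\|f^t\|_t\le1$. This is trivial for $t=1$, and by \eqref{product} it passes from $t$ to $t+1$. Thus
\begin{equation}\label{ball}
\|f^t\|_t\le1\qquad\text{for all }t\ge1,\ f\in\HO.
\end{equation}

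\begin{proof}[Proof of Theorem \ref{logthm}]
Composition with $u$ maps $\HH_{1+\sigma}$ contractively into $\HH(s^{1+\sigma})$. By (F2) and (F3) we may therefore assume $\HH=H^2_d$. Contractive multipliers of $H^2_d$ are contractive on $\HH_{1+\sigma}$, so we may also assume that $h$ is free outer with $\|h\|=1$. By Lemma \ref{approx} it is enough to treat stable polynomials $f,h$ in finitely many variables.

Apply Proposition \ref{loewner}(b) with $f_0=h$, $f_1=f$ and $\lambda=\sigma/(1+\sigma)$. It gives
$$f^\sigma h=e^{-(1+\sigma)a}f_\lambda^{1+\sigma},$$
where $a\succeq0$ and $f_\lambda\in\HO$. Hence $\|f^\sigma h\|_{1+\sigma}\le1$ by \eqref{ball}.

For any $\HH$, the inequality just proved says that
\begin{equation}\label{kernel}
s_y(x)\big(s_y(x)^\sigma-f^\sigma(x)\overline{f^\sigma(y)}\big)
\end{equation}
is positive definite. Divide by $\sigma$ and let $\sigma\to0$.
\end{proof}

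\begin{proof}[Proof of Theorem \ref{main}]
The inequality is the case $h=f$ of Theorem \ref{logthm}. For $f=s_y$ both sides equal $s_y(y)^{t/2}$.

Suppose that $t>1$ and $\|f^t\|_{s^t}=\|f\|=1$. Then $Uf$ also gives equality in $H^2_d$. By (F2) it suffices to show that $Uf$ is a multiple of some $K_a$, so we assume $\HH=H^2_d$. Put $v=f^t$ and $\sigma=(t-1)/2$. Write $\omega^\alpha(z,w)=f^\alpha(z)\overline{f^\alpha(w)}$, and let $N=K(K^\sigma-\omega^\sigma)$ be the kernel \eqref{kernel}. We have
$$K^t-\omega^t=NK^\sigma+N\omega^\sigma+(K-\omega)\omega^{2\sigma},$$
and each term on the right is positive definite. If $y$ lies in the unit ball of the space with kernel $NK^\sigma$, it follows that $y\otimes y+v\otimes v\le I$ on $\HH_t$. Since $\|v\|_t=1$, this forces $y\perp v$.

That space contains $N(\cdot,w)\,q/K_w$ for every $w\in\Bd$ and every polynomial $q$, because $q/K_w\in\HH_\sigma$. Hence
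$$\big(K_w^\sigma-\overline{f^\sigma(w)}f^\sigma\big)q\perp v\quad\text{in }\HH_t.$$
Subtract a multiple of the same relation for $w=0$ to eliminate $f^\sigma$. We find constants $c_w$ with $(K_w^\sigma-c_w)q\perp v$ for all $q$. So $v$ is an eigenvector of the adjoint of multiplication by $K_w^\sigma$ on $\HH_t$.

For small $w$, the function $\la z,w\ra=1-(K_w^\sigma)^{-1/\sigma}$ is a power series in $K_w^\sigma-1$ that converges in multiplier norm. Therefore $M_{z_i}^*v=\overline{a_i}v$ for some numbers $a_i$. Then $\la z^\alpha,v\ra_t=a^\alpha v(0)$ for each multi-index $\alpha$, and so $\|v\|_t^2=v(0)^2\sum_nc_n(t)|a|^{2n}$. It follows that $a\in\Bd$ and $v=v(0)K_a^t$. Thus $f=f(0)K_a$.
\end{proof}

\section{The Drury--Arveson and Dirichlet spaces}\label{S8}

\begin{example}\label{ex:cyclic}
Theorem \ref{main} fails for cyclic functions, with any constant. Let $d=10$, $t=3/2$, and $q=z_1^2+\dots+z_{10}^2$. For $0<r<1$ the polynomial $f_r=1-rq$ has no zeros in the closed ball. It is therefore an invertible multiplier of $H^2_{10}$, and $\|f_r\|^2\le11$.

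On homogeneous polynomials of degree $n\ge2$ we have $M_q^*=\frac1{n(n-1)}\sum_j\partial_j^2$. This gives $\|q^k\|^2=\frac{2k+8}{2k-1}\|q^{k-1}\|^2$, and so $\|q^k\|^2\asymp k^{9/2}$. Also $\binom tk^2\asymp k^{-5}$ and $c_{2k}(t)\asymp k^{1/2}$. Hence
$$\|f_r^t\|_t^2=\sum_{k\ge0}\binom tk^2\frac{r^{2k}\|q^k\|^2}{c_{2k}(t)}\asymp1+\sum_{k\ge1}\frac{r^{2k}}k\to\infty\quad\text{as }r\to1.$$
\end{example}

\begin{example}
The range $t\ge1$ cannot be enlarged. For $f=1+\varepsilon z^2\in H^2$ we have $\|f^t\|_t^2=1+\frac{2t}{t+1}\varepsilon^2+O(\varepsilon^4)$, while $\|f\|^{2t}=1+t\varepsilon^2+O(\varepsilon^4)$. For $0<t<1$ and small $\varepsilon$, the first quantity is larger.
\end{example}

\begin{example}\label{ex:hypo}
Let $\psi=g=z_1z_2$ in $H^2_2$. Then $\|M_\psi^*g\|^2=1/4$ and $\|\psi g\|^2=1/6$, so $M_\psi$ is not hyponormal. The free outer factor of $g$ is $f=1/\sqrt2$, and $\|\psi f\|^2=1/4$. Thus equality holds in Theorem \ref{hypo}.
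\end{example}

\begin{example}
In the Dirichlet space, $z-\lambda$ is a multiple of a free outer function exactly when $|\lambda|\ge\sqrt2$. For $|\lambda|<\sqrt2$ its free outer factor is $(2-\overline\lambda z)/\sqrt2$, see \cite[Example 10.3]{AHMR}. Theorem \ref{weak} gives the exact norms
\begin{align*}
\|(z-\lambda)^2\|_\odot&=2+|\lambda|^2&&\text{if }|\lambda|\ge\sqrt2,\\
\|(z-\lambda)(2-\overline\lambda z)\|_\odot&=\sqrt2\,(2+|\lambda|^2)&&\text{if }|\lambda|<\sqrt2.
\end{align*}
It also shows that $(z-\lambda)^2/\|(z-\lambda)^2\|_\odot$ is an extreme point of the unit ball of $D\odot D$ if and only if $|\lambda|\ge\sqrt2$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AHMR} A. Aleman, M. Hartz, J. E. McCarthy and S. Richter, \emph{Free outer functions in complete Pick spaces}, arXiv:2203.08179. Our references follow the numbering of the March 2022 version.

\bibitem{AP} A. Arias and G. Popescu, \emph{Factorization and reflexivity on Fock spaces}, Integral Equations Operator Theory 23 (1995).

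\bibitem{BKSZ} O. F. Brevig, A. Kulikov, K. Seip and I. Zlotnikov, \emph{Contractive Hardy--Littlewood inequalities in the Dirichlet range}, arXiv:2510.14333.

\bibitem{BOSZ} O. F. Brevig, J. Ortega-Cerd\`a, K. Seip and J. Zhao, \emph{Contractive inequalities for Hardy spaces}, Funct. Approx. Comment. Math. 59 (2018).

\bibitem{Bu} J. Burbea, \emph{Sharp inequalities for holomorphic functions}, Illinois J. Math. 31 (1987).

\bibitem{Ca} T. Carleman, \emph{Zur Theorie der Minimalfl\"achen}, Math. Z. 9 (1921).

\bibitem{DP} K. R. Davidson and D. R. Pitts, \emph{Invariant subspaces and hyper-reflexivity for free semigroup algebras}, Proc. London Math. Soc. 78 (1999).

\bibitem{dLR} K. de Leeuw and W. Rudin, \emph{Extreme points and extremum problems in $H_1$}, Pacific J. Math. 8 (1958).

\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. 176 (2012).

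\bibitem{HW} F. Hang and X. Wang, \emph{A simpler proof of Frank and Lieb's sharp inequality on the Heisenberg group}, arXiv:2211.10301.

\bibitem{Ha} M. Hartz, \emph{Every complete Pick space satisfies the column-row property}, Acta Math. 231 (2023).

\bibitem{JM} M. T. Jury and R. T. W. Martin, \emph{Factorization in weak products of complete Pick spaces}, Bull. Lond. Math. Soc. 51 (2019).

\bibitem{Kal} D. Kalaj, \emph{The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type}, arXiv:2607.20055.

\bibitem{Ku} A. Kulikov, \emph{Functionals with extrema at reproducing kernels}, Geom. Funct. Anal. 32 (2022).

\bibitem{LS} X. Li and G. Su, \emph{Contraction property on complex hyperbolic ball}, arXiv:2411.01911.

\bibitem{Ll} A. Llinares, \emph{Contractive inequalities between Dirichlet and Hardy spaces}, arXiv:2209.14104.

\bibitem{Po} G. Popescu, \emph{Multi-analytic operators on Fock spaces}, Math. Ann. 303 (1995).

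\bibitem{Ru} W. Rudin, \emph{Function theory in the unit ball of $\mathbb C^n$}, Springer, 1980.

\end{thebibliography}
\end{document}
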